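\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ab}{\overline a}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Regularity with a square integrable stream matrix]{Homogenization and large-scale regularity with a square integrable stream matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider elliptic equations with a stationary, ergodic, divergence-free drift whose stream matrix is only square integrable. In every dimension we prove strong $H^1$-convergence of the two-scale expansion, a large-scale $C^{1,\alpha}$-estimate for bounded solutions off a set of vanishing density, a first-order Liouville theorem, and, for smooth coefficients, the quenched invariance principle. We also find the exact range of $p$ for which an $L^p$-integrable stream matrix forces the excess to decay in the energy norm: $p\geq2$ if $d=2$, $p>2$ if $d=3$, and $p\geq d-1$ if $d\geq4$.
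\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large-scale behavior, in dimension $d\geq2$, of the equation
\begin{equation}\label{eq}
-\nabla\cdot a(x/\ve)\nabla u^\ve+\ve^{-1}b(x/\ve)\cdot\nabla u^\ve=f\ \text{ in }U,\qquad u^\ve=g\ \text{ on }\partial U,
\end{equation}
for a random divergence-free drift $b$. The environment is generated by a jointly measurable, measure preserving, ergodic group $\{\tau_x\}_{x\in\R^d}$ on a probability space $(\Omega,\mathcal F,\mathbb P)$. We set $a(x)=A(\tau_x\omega)$, $s(x)=S(\tau_x\omega)$, and $b_i=\partial_ks_{ik}$, summing over repeated indices. Our standing assumption is that, for some $0<\lambda\leq\Lambda$ and every $\xi\in\R^d$, almost surely,
\begin{equation}\label{steady}
|A\xi|\leq\Lambda|\xi|,\qquad A\xi\cdot\xi\geq\lambda|\xi|^2,\qquad S=-S^t\in L^2(\Omega;\R^{d\times d}),\qquad b\in L^2_\loc(\R^d;\R^d).
\end{equation}
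The last condition is qualitative and makes \eqref{eq} well-posed. The stream matrix $S$ puts the operator in divergence form,
\[\cL=-\nabla\cdot(a+s)\nabla,\]
and a solution is an $H^1_\loc$-function satisfying the equation in distributions. Let $\phi=(\phi_1,\ldots,\phi_d)$ be the correctors, let $\ab$ be the homogenized matrix, and let $v$ solve \eqref{eq} with $a=\ab$ and $b=0$. The harmonic coordinates, the corrected affine functions, and the excess are
\[Y=x+\phi,\qquad\cH=\{c+\xi\cdot Y\colon c\in\R,\ \xi\in\R^d\},\qquad\Exc(u;r)=\inf_{\ell\in\cH}\fint_{B_r}|\nabla u-\nabla\ell|^2.\]

Under the assumption $S\in L^{d\vee(2+\delta)}$, Fehrman \cite{F1} proved three theorems: strong convergence of the two-scale expansion, large-scale decay of the excess, and a first-order Liouville principle. We determine what remains of them when $S\in L^2$. This is the natural endpoint: for the shear flows of Section~\ref{sec_counter}, the effective diffusivity along the flow is $1+\E[\sum_jS_{1j}^2]$. See also Komorowski and Olla \cite{KO}.

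Our first result is that homogenization holds at this endpoint, in both its analytic and its probabilistic form.

\begin{thm*}[cf.\ Theorems~\ref{thm_ts} and \ref{thm_qip} below]
Assume \eqref{steady}. For a $C^{2,\alpha}$-domain $U$, $f\in C^\alpha(\overline U)$, and $g\in C^{2,\alpha}(\partial U)$, almost surely,
\[\lim_{\ve\to0}\|u^\ve-v-\ve\phi_i(\cdot/\ve)\partial_iv\|_{H^1(U)}=0.\]
If the realizations of $a$ and $s$ are smooth, then the diffusion generated by $-\cL$ satisfies the quenched invariance principle.
\end{thm*}

The second result is a large-scale regularity estimate under the same assumption. Its righthand side involves the norm
\[\|u\|_R=\esssup_{B_R}\frac{|u|}{1+|\phi|/R}\leq\|u\|_{L^\infty(B_R)}.\]

\begin{thm*}[cf.\ Theorem~\ref{thm_reg} below]
Assume \eqref{steady}. Almost surely there are sets $\cG_r\subseteq B_r$ with $|\cG_r|/|B_r|\to1$ such that, for each $\alpha\in(0,1)$, for $R_0(\omega,\alpha)\leq r\leq R/2$, and for every solution of $\cL u=0$ in $B_R$,
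\[\inf_{\ell\in\cH}\frac1{r^d}\int_{\cG_r}\Big(\frac{|u-\ell|}r+|\nabla u-\nabla\ell|\Big)\leq C\Big(\frac rR\Big)^\alpha\frac{\|u\|_R}R.\]
\end{thm*}

The decay of the excess itself requires more, and we find exactly how much. Call $p\in[2,\infty)$ \emph{admissible} if
\begin{equation}\label{adm}
d=2,\qquad\text{or}\qquad d=3\text{ and }p>2,\qquad\text{or}\qquad d\geq4\text{ and }p\geq d-1.
\end{equation}

\begin{thm*}[cf.\ Theorems~\ref{thm_exc} and \ref{thm_counter} below]
Assume \eqref{steady}. If $S\in L^p$ for an admissible $p$ then, almost surely, for each $\alpha\in(0,1)$, for $R_0(\omega,\alpha)\leq r\leq R$, and for every solution in $B_R$,
\[\Exc(u;r)\leq C(r/R)^{2\alpha}\Exc(u;R).\]
For every other $p\geq2$ there is an environment with $A=I$, $S\in L^p$, and a smooth bounded drift in which this estimate almost surely fails, even for $\alpha=0$ and solutions on the whole space.
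\end{thm*}

Nevertheless, the Liouville theorem holds in every dimension with two moments. It contains the statement of \cite{F1} with the exponent $d\vee(2+\delta)$ replaced by $2$, for which the growth is measured in $L^\infty$.

\begin{thm*}[cf.\ Theorem~\ref{thm_lvl} below]
Assume \eqref{steady}. Almost surely, a solution of $\cL u=0$ in $\R^d$ belongs to $\cH$ if and only if $\liminf_{R\to\infty}R^{-1-\alpha}\|u\|_R=0$ for some $\alpha\in(0,1)$.
\end{thm*}

With two moments there is no Caccioppoli inequality in $L^2$, because thin channels of fast flow can carry energy into the interior of a ball. We replace it by a barrier. For an integrable $F\geq|A+S|^2$ we construct a stationary, almost everywhere finite function $V\geq0$ with $\cL V\geq F-2\E[F]$. Adding $V$ to solutions of $\cL q+Fq/k=0$ produces a supersolution of almost quadratic growth, which dominates the error $u-\ell$ pointwise, including inside the channels. The same functions $q$ give tightness for the diffusion.

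Two questions are not decided here: whether $\cG_r$ can be replaced by $B_r$, and whether, for inadmissible $p$, the growth in the Liouville theorem can be measured in the energy norm.

\subsection{The organization of the paper}
Section~\ref{sec_cor} recalls the corrector and identifies weak limits of supersolutions. Section~\ref{sec_hom} proves the two homogenization theorems. In Section~\ref{sec_lsr} we build the barrier, prove the two regularity estimates, and construct the counterexample. The Liouville theorem is deduced in Section~\ref{sec_lvl}.

\subsection{Overview of the literature}
For square integrable stream matrices, Oelschl\"ager \cite{Oel} and, on the lattice, Kozma and T\'oth \cite{KT} proved limit theorems in probability with respect to the environment. T\'oth \cite{T2} recently relaxed the ellipticity in the latter result. Quenched results for the process have required more. Fannjiang and Komorowski \cite{FK} proved the invariance principle for $p>d$, and T\'oth \cite{T1} proved the central limit theorem on the lattice for $p>2$.

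The exponent $d\vee(2+\delta)$ goes back to Avellaneda and Majda \cite{AM}. For $S\in L^2$, Fannjiang \cite{Fa} homogenized the Dirichlet problem and obtained two-term asymptotics using approximate correctors. The published version \cite{F2} of \cite{F1} proves quenched weak convergence in $H^1$ for $S\in L^2$, and keeps the exponent $d\vee(2+\delta)$ for strong convergence, regularity, and the Liouville theorem. Theorem~\ref{thm_ts} is a short step from these works, by convergence of energies in the spirit of Zhikov \cite{Zh}. The main contribution of the paper lies in the other theorems.

Large-scale regularity originates with the compactness method of Avellaneda and Lin \cite{AL}, which we use. The intrinsic excess is that of Gloria, Neukamm, and Otto \cite{GNO}, and Bella, Fehrman, and Otto \cite{BFO} extended their theory to degenerate coefficients. The coarse-grained ellipticity of Armstrong and Kuusi \cite{AK} allows very general coefficients, but the moment condition it yields here is $p>d$; see Lau \cite{Lau}. Benjamini, Duminil-Copin, Kozma, and Yadin \cite{BDKY} used entropy to exclude sublinear harmonic functions in diffusive stationary environments.

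The gain from $d$ to $d-1$ through the Sobolev inequality on well-chosen spheres is taken from Bella and Sch\"affner \cite{BS}. Albritton and Dong \cite{AD} applied it to the local boundedness problem with divergence-free drift. Thin channels are a known obstruction to local boundedness and to uniform sublinearity of correctors \cite{AD,BCKW}. Proposition~\ref{prop_q} is an estimate of Agmon type \cite{Ag}. Its probabilistic use amounts to a time change, a device used in periodic media by Ba and Mathieu \cite{BM}. The function $V$ is an elliptic analogue of the filling scheme of ergodic theory.

\section{The homogenization corrector}\label{sec_cor}

We first justify the test functions used in the paper. We then recall the corrector and prove the compactness statement, Proposition~\ref{prop_lim}, on which the later sections rely. Unless indicated otherwise, $c$ and $C$ depend only on $d$, $\lambda$, $\Lambda$, $\E[|S|^2]$, and fixed exponents. We write $[t]_M=(t\wedge M)\vee(-M)$. For a random variable $Z$ we set $Z^\ve(x)=Z(\tau_{x/\ve}\omega)$, and $\cL^\ve$ is the operator with coefficients $a^\ve=A^\ve$ and $s^\ve=S^\ve$.

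\subsection{Test functions}
Let $O$ be open and $u\in H^1_\loc(O)$. By skew-symmetry and density, $\int s\nabla u\cdot\nabla\zeta=\int(b\cdot\nabla u)\zeta$ for Lipschitz $\zeta$ with compact support. The pairing
\[\langle\cL u,\psi\rangle=\int a\nabla u\cdot\nabla\psi+(b\cdot\nabla u)\psi\]
is defined for bounded, compactly supported $\psi\in H^1(O)$. By mollification, such $\psi$ may be used to test an equation, or an inequality if $\psi\geq0$, whose righthand side lies in $L^1_\loc+H^{-1}_\loc$. If $\beta$ is bounded and Lipschitz with primitive $\hat\beta$, the first identity applied to $\hat\beta(u)$ gives
\begin{equation}\label{test}
\langle\cL u,\beta(u)\zeta\rangle=\int\zeta\beta'(u)\,a\nabla u\cdot\nabla u+\beta(u)(a+s)\nabla u\cdot\nabla\zeta.
\end{equation}
The support condition on $\zeta$ may be dropped if $O$ is bounded and $\beta(u),\hat\beta(u)\in H^1_0(O)$.

Suppose that $\cL u\geq h\in L^1_\loc$. Taking $\beta(t)=[(M-t)_+/\delta]_1$ and letting $\delta\to0$ yields
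\begin{equation}\label{kato}
\cL(u\wedge M)\geq h\one_{\{u<M\}}.
\end{equation}
If also $u\geq1$, then testing with $\zeta^2/u$ yields Moser's logarithmic estimate
\begin{equation}\label{log}
\int\zeta^2|\nabla\log u|^2\leq C\int|a+s|^2|\nabla\zeta|^2+|h|\zeta^2.
\end{equation}

Each Dirichlet problem below is solved by truncating the unbounded coefficients, applying the Lax--Milgram theorem or its version for strongly monotone Lipschitz operators, and passing to a weak limit. The energy bounds are uniform by skew-symmetry. Testing a difference $w$ of two solutions with $[w_+]_1$ proves the comparison principle and uniqueness.

\subsection{The corrector}
Let $\mathcal D$ be the span of the random variables $\int Z(\tau_x\omega)\rho(x)\,dx$ with $Z\in L^\infty(\Omega)$ and $\rho\in C^\infty_c(\R^d)$. For $\psi\in\mathcal D$, let $D\psi$ be the gradient of $x\mapsto\psi(\tau_x\omega)$ at zero. Let $L^2_{\rm pot}$ be the closure of $D\mathcal D$ in $L^2(\Omega;\R^d)$, and let $L^2_{\rm sol}$ be its orthogonal complement. We use the following standard facts; see \cite[Chapter~7]{JKO} and \cite[Proposition~2.1]{F1}.
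\begin{itemize}
\item If $Z\in L^1(\Omega)$ then, almost surely, $Z^\ve\rightharpoonup\E[Z]$ weakly in $L^1_\loc$. In particular, $Z^\ve$ is locally equi-integrable as $\ve\to0$.
\item If $Z\in L^1(\Omega;\R^d)$ and $\E[Z\cdot D\psi]=0$ for all $\psi\in\mathcal D$, written $D\cdot Z=0$, then almost every realization of $Z$ is divergence-free.
\item If $\Phi\in L^2_{\rm pot}$ then $\E[\Phi]=0$ and, almost surely, its realization is the gradient of some $\phi\in H^1_\loc$ with $\fint_{B_1}\phi=0$ and $\ve\phi(\cdot/\ve)\to0$ in $L^2_\loc$.
\end{itemize}
The next statement is \cite[Proposition~2.3]{F1}. We include a short proof.

\begin{prop}\label{prop_cor}
Assume \eqref{steady}. For each $Z\in L^2(\Omega;\R^d)$ there is a unique $\Phi\in L^2_{\rm pot}$ with $D\cdot((A+S)\Phi+Z)=0$. It satisfies $\E[(A\Phi+Z)\cdot\Phi]=0$.
\end{prop}

\begin{proof}
Existence follows by truncating $S$ and taking a weak limit. Let $\Phi$ be any solution, with potential $\phi$. Fix $\zeta\in C^\infty_c$ with integral one, test with $[\phi]_{\delta R}\,\zeta(\cdot/R)$, and divide by $R^d$. By the ergodic theorem, the term containing $\nabla\zeta$ is $O(\delta)$ as $R\to\infty$. The other term converges to $\E[(A\Phi+Z)\cdot\Phi]$, by equi-integrability and because $\{|\phi|\geq\delta R\}$ has vanishing density on scale $R$. Letting $\delta\to0$ proves the identity, and the case $Z=0$ gives uniqueness.
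\end{proof}

Let $\Phi_i$ correspond to $Z=(A+S)e_i$, with potential $\phi_i$, and set $\ab e_i=\E[(A+S)(e_i+\Phi_i)]$. The energy identity gives
\begin{equation}\label{abar}
\ab\xi\cdot\xi=\E[A(\xi+\xi_i\Phi_i)\cdot(\xi+\xi_i\Phi_i)]\geq\lambda|\xi|^2.
\end{equation}
We write $\overline\cL=-\nabla\cdot\ab\nabla$ and fix
\[F=1+|A+S|^2+\sum_i|e_i+\Phi_i|^2,\qquad\Gamma=2\E[F]\leq C.\]
The realization of $F$ is also denoted by $F$.

\begin{prop}\label{prop_lim}
Assume \eqref{steady}. The following holds on a set of full probability. Let $O$ be bounded and open, let $\ve=\ve_n\to0$, and let $u_n\rightharpoonup u$ in $H^1(O)$, with $\cL^\ve u_n\geq h_n$ for a sequence $h_n$ bounded in $L^1(O)$. Then
\begin{equation}\label{flux}
(a^\ve+s^\ve)\nabla u_n\rightharpoonup\ab\nabla u\quad\text{weakly in }L^1(O).
\end{equation}
Suppose further that $\zeta\geq0$ is bounded, that $\nabla u$ is bounded on $\{\zeta>0\}$, and that $\int\zeta a^\ve\nabla u_n\cdot\nabla u_n\to\int\zeta\ab\nabla u\cdot\nabla u$. Then
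\begin{equation}\label{strong}
\int\zeta\,|\nabla u_n-(e_i+\Phi_i^\ve)\partial_iu|^2\to0.
\end{equation}
\end{prop}

\begin{proof}
We show that, for each fixed $Z\in L^2(\Omega;\R^d)$, almost surely for all such sequences,
\begin{equation}\label{twoscale}
Z^\ve\cdot\nabla u_n\rightharpoonup\E[Z\cdot(e_i+\Phi_i)]\partial_iu\quad\text{weakly in }L^1(O).
\end{equation}
The lefthand side is equi-integrable, so it suffices to test with $\eta\in C^\infty_c(O)$.

A field orthogonal to $(A+S)^tD\mathcal D+L^2_{\rm sol}$ is potential and solves the equation of Proposition~\ref{prop_cor} with zero data, so it vanishes. Hence, for each $j\geq1$, we can write
\[Z=(A+S)^tD\psi+J+Z',\qquad\psi\in\mathcal D,\quad J\in L^2_{\rm sol},\quad\|Z'\|_{L^2(\Omega)}\leq1/j.\]
The distributions $\cL^\ve u_n-h_n$ are nonnegative and the fluxes are bounded in $L^1$. So the $\cL^\ve u_n$ are measures of locally bounded variation. Testing with $\ve\psi^\ve\eta$ therefore gives $\int\eta(a^\ve+s^\ve)\nabla u_n\cdot(D\psi)^\ve\to0$. Next, by Rellich's theorem,
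\[\int\eta J^\ve\cdot\nabla u_n=-\int u_nJ^\ve\cdot\nabla\eta\to\int\eta\,\E[J]\cdot\nabla u.\]
The contribution of $Z'$ is $O(1/j)$ in the limit, and $\E[Z\cdot(e_i+\Phi_i)]=\E[J]\cdot e_i+O(1/j)$ by the corrector equation. This proves \eqref{twoscale}, using the ergodic theorem for only countably many variables.

Taking for $Z$ the rows of $A+S$ gives \eqref{flux}. For \eqref{strong}, put $P=(e_i+\Phi_i^\ve)\partial_iu$ and expand $\int\zeta a^\ve(\nabla u_n-P)\cdot(\nabla u_n-P)$. By the hypothesis and \eqref{abar}, both diagonal terms converge to $\int\zeta\ab\nabla u\cdot\nabla u$. By \eqref{twoscale} with $Z=(A+A^t)(e_k+\Phi_k)$, the cross terms converge to $-2$ times this quantity.
\end{proof}

\section{Quenched stochastic homogenization}\label{sec_hom}

In this section we prove the convergence of the two-scale expansion in Theorem~\ref{thm_ts} and the invariance principle in Theorem~\ref{thm_qip}. The decay estimate of Proposition~\ref{prop_q} is used again in Section~\ref{sec_lsr}.

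\subsection{The two-scale expansion}
By Schauder theory, the following statement covers the data considered in the introduction.

\begin{thm}\label{thm_ts}
Assume \eqref{steady}. Let $U$ be bounded and open, let $f\in L^2(U)$, and let $g\colon\R^d\to\R$ be Lipschitz. Let $u^\ve,v\in g+H^1_0(U)$ solve $\cL^\ve u^\ve=f$ and $\overline\cL v=f$, and suppose that $v\in W^{2,\infty}(U)$. Then, almost surely,
\[\lim_{\ve\to0}\|u^\ve-v-\ve\phi_i(\cdot/\ve)\partial_iv\|_{H^1(U)}=0.\]
\end{thm}

\begin{proof}
The function $w=u^\ve-g$ solves $\cL^\ve w=f+\nabla\cdot(a^\ve+s^\ve)\nabla g$. Test with $[w]_M$ and let $M\to\infty$. This shows that $u^\ve$ is bounded in $H^1(U)$ as $\ve\to0$ and, by skew-symmetry, that
\[\int_Ua^\ve\nabla u^\ve\cdot\nabla u^\ve=\int_Uf(u^\ve-g)+(a^\ve+s^\ve)\nabla u^\ve\cdot\nabla g.\]
By \eqref{flux}, every weak limit of $u^\ve$ equals $v$. The righthand side therefore converges to
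\[\int_Uf(v-g)+\ab\nabla v\cdot\nabla g=\int_U\ab\nabla v\cdot\nabla v,\]
so that \eqref{strong} holds with $\zeta=1$. Finally, $u^\ve\to v$ and $\ve\phi_i(\cdot/\ve)\to0$ in $L^2(U)$.
\end{proof}

\subsection{The invariance principle}
The potential in the next proposition is chosen so that it absorbs the stream matrix.

\begin{prop}\label{prop_q}
Assume \eqref{steady}. For $\rho,k>0$, let $q\in1+H^1_0(B_\rho)$ solve $\cL q+Fq/k=0$, and set $q=1$ outside $B_\rho$. Then $0\leq q\leq1$, $\cL q\geq-F/k$ in $\R^d$, and, for every integer $m\geq1$,
\[\int_{B_{\rho/2}}q^2+\rho^2|\nabla q|^2\leq C_m\Big(\frac k{\rho^2}\Big)^m\int_{B_\rho}F.\]
The same holds for balls with any center.
\end{prop}

\begin{proof}
The bounds $0\leq q\leq1$ hold for the truncated problems and pass to the limit. For $0\leq\zeta\in C^\infty_c(\R^d)$, test the equation for $1-q$ with $\zeta[(1-q)/\delta]_1$. Dropping the nonnegative first term of \eqref{test} and letting $\delta\to0$ gives $\cL(1-q)\leq F/k$ in $\R^d$. For $\zeta$ supported in $B_\rho$, testing with $\zeta^2q$ and using $|a+s|^2\leq F$ gives
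\[\int\zeta^2|\nabla q|^2+\frac1k\int\zeta^2Fq^2\leq C\int|\nabla\zeta|^2Fq^2.\]
Apply this on $m$ concentric annuli between the radii $3\rho/4$ and $\rho$ to bound $\int_{B_{3\rho/4}}Fq^2$. One further application bounds the gradient.
\end{proof}

\begin{thm}\label{thm_qip}
Assume \eqref{steady}, and suppose that almost every realization of $a$ and $s$ is smooth. For almost every $\omega$, the diffusion $X$ with generator $-\cL$ started from zero does not explode, and $X^\ve_t=\ve X_{t/\ve^2}$ converges in law in $C([0,\infty);\R^d)$ to a Brownian motion with covariance $\ab+\ab^t$.
\end{thm}

\begin{proof}
Let $P_x$ be the law of the minimal diffusion in the environment $\omega$. Its density $p_t(x,y)$ is the increasing limit of Dirichlet heat kernels on balls. It is positive and has integral at most one in each variable. Since $s$ drops out of the energy identities for $\cL$ and its adjoint, Nash's argument \cite{Na} gives
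\begin{equation}\label{nash}
p_t(x,y)\leq Ct^{-d/2}.
\end{equation}
Let $\cA_t=\int_0^tF(X_{t'})\,dt'$. Let $T$ be the exit time from a ball $B_\rho(y)$ on which $F$ has average at most $\Gamma$, and write $T_\rho$ when $y=0$. By the Feynman--Kac formula $q(x)=E_x[\exp(-\cA_T/k)]$. Proposition~\ref{prop_q} and H\"older's inequality then give, for every $m$,
\begin{equation}\label{exit}
\int_{B_{\rho/2}(y)}P_x[\cA_T\leq k]\,dx\leq C_m(k/\rho^2)^m\rho^d.
\end{equation}

\emph{Step 1: the martingale part.} Letting $\rho\to\infty$ in \eqref{exit} shows that $\cA$ is infinite at the lifetime $T_\infty$, for almost every starting point. By the Markov property at small times, this holds for every starting point. On the other hand, stationarity gives, for $Z\geq0$,
\[\E\int p_t(0,y)Z(\tau_y\omega)\,dy=\E\Big[Z\int p_t(y,0)\,dy\Big]\leq\E[Z].\]
Hence $\cA_{t\wedge T_\infty}$ is almost surely finite, and so $T_\infty=\infty$. The last display is then an equality for $Z=1$, and hence for all $Z$. So $\mathbb P$ is invariant for the process $\tau_{X_t}\omega$, and it is ergodic because $p_t>0$.

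By Birkhoff's theorem and \eqref{abar}, almost surely $\cA_t/t\to\E[F]$, and the continuous local martingale $Y(X_t)$ satisfies $\langle Y(X)\rangle_t/t\to\ab+\ab^t$. The martingale central limit theorem shows that $\ve Y(X_{t/\ve^2})$ converges to the stated Brownian motion for almost every $\omega$.

\emph{Step 2: confinement.} Fix $K\geq1$ and $j_0\geq1$. For large $n$ and $j_0\leq j\leq n$, put $t_j=16^j$ and $\rho_j=K2^{n+j}$. The Markov property at time $t_j$, \eqref{nash}, and \eqref{exit} with $2m>d$ give, for $j<n$,
\[P_0\big[T_{\rho_j}>t_j,\ T_{\rho_{j+1}}\leq t_{j+1},\ \cA_{t_{j+1}}\leq\Gamma t_{j+1}\big]\leq C\big(\rho_j/\sqrt{t_j}\big)^{d-2m}\leq C2^{j-n}/K.\]
As $n\to\infty$, $P_0[T_{\rho_{j_0}}\leq t_{j_0}]\to0$. As $j_0\to\infty$, the probability that $\cA_t\leq\Gamma t$ for all $t\geq t_{j_0}$ tends to one. Since $\rho_n=K\sqrt{t_n}$, summing over $j$ shows that, for all $K,t>0$,
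\begin{equation}\label{conf}
\limsup_{\ve\to0}P_0\Big[\sup_{t'\leq t}|X^\ve_{t'}|>K\sqrt t\Big]\leq C/K.
\end{equation}

\emph{Step 3: tightness.} Fix $t,K,\eta>0$ and cover $B_K$ by finitely many balls $B_{\eta/2}(y)$. For small $\ve$, the average of $F^\ve$ on each $B_\eta(y)$ is at most $\Gamma$. Fix $\delta>0$ and consider the intervals $[i\delta,(i+1)\delta]$ with $1\leq i\leq t/\delta$. With probability tending to one, $\ve^2\cA_{\cdot/\ve^2}$ increases by at most $\Gamma\delta$ on each of them. By the rescaled forms of \eqref{nash} and \eqref{exit}, the probability that this happens, and that on one of these intervals $X^\ve$ starts in $B_K$ and moves by more than $2\eta$, is at most
\[C(t,K,\eta,m)\,\delta^{m-1-d/2}.\]
This vanishes as $\delta\to0$ if $m$ is large. The interval $[0,\delta]$ and the event of leaving $B_K$ are controlled by \eqref{conf}. So the laws of $X^\ve$ are tight.

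Finally, \eqref{nash}, \eqref{conf}, and the convergence $\ve\phi(\cdot/\ve)\to0$ in $L^2_\loc$ show that $\ve\phi(X_{t/\ve^2})\to0$ in probability for each $t$. Step~1 therefore identifies the limit.
\end{proof}

\section{The large-scale regularity estimate}\label{sec_lsr}

The stationary supersolution is constructed in Proposition~\ref{prop_V}. Proposition~\ref{prop_point} uses it to turn integral bounds on a solution into a pointwise bound, and Theorem~\ref{thm_reg} follows by compactness. Theorems~\ref{thm_exc} and \ref{thm_counter} then settle the decay of the excess. No smoothness of the coefficients is assumed.

\subsection{The barrier}

\begin{prop}\label{prop_V}
Assume \eqref{steady}. Almost surely there is a function $V\colon\R^d\to[0,\infty)$ such that $r^{-2}V(r\,\cdot)\to0$ locally in measure as $r\to\infty$ and, for every $M>0$,
\begin{equation}\label{V}
V\wedge M\in H^1_\loc(\R^d)\qquad\text{and}\qquad\cL(V\wedge M)\geq F\one_{\{V<M\}}-\Gamma.
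\end{equation}
\end{prop}

\begin{proof}
Let $\Theta(t)=t_+\wedge1$. For $y\in\R^d$ and $n\geq1$, let $v_{n,y}\in H^1_0(B_n(y))$ solve
\[\cL v_{n,y}+\Gamma\Theta(v_{n,y})=F\wedge n,\]
and extend it by zero. It is measurable in $\omega$, being the unique limit of measurable approximations. By comparison, $0\leq v_{j,y}\leq v_{n,y'}$ whenever $B_j(y)\subseteq B_n(y')$. Write $v_n=v_{n,0}$. The increasing limit $V=\lim_nv_n\in[0,\infty]$ does not depend on the center, so it is a stationary field.

Testing with $[v_n/\delta]_1$ and letting $\delta\to0$ gives $\Gamma\int_{B_n}\Theta(v_n)\leq\int_{B_n}F$. Hence, for $1\leq j<n$,
\[\frac{|B_n|}2\geq\E\int_{B_n}\Theta(v_n)\geq\E\int_{B_{n-j}}\Big(\fint_{B_1(y)}\Theta(v_{j,y})\Big)dy=|B_{n-j}|\,\E\fint_{B_1}\Theta(v_j).\]
Letting $n\to\infty$ and then $j\to\infty$ shows that $\E\fint_{B_1}\Theta(V)\leq1/2$. By the ergodic theorem, $\{V<1\}$ almost surely has positive measure.

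Since $\cL v_n\geq-\Gamma$ in $B_n$, estimate \eqref{log} bounds $\nabla\log(1+v_n)$ in $L^2_\loc$. Also $v_n<1$ on the fixed set $\{V<1\}$, so the Poincar\'e inequality bounds $\log(1+v_n)$ in $H^1_\loc$. Thus $V$ is finite almost everywhere and $v_n\wedge M\rightharpoonup V\wedge M$ in $H^1_\loc$. By \eqref{kato},
\[\cL(v_n\wedge M)\geq(F\wedge n)\one_{\{V<M\}}-\Gamma\quad\text{in }B_n,\]
which yields \eqref{V}. Finally, by the ergodic theorem, the density of $\{V>M\}$ is $\E\fint_{B_1}\one_{\{V>M\}}$, and this vanishes as $M\to\infty$.
\end{proof}

We define
\[\cG_r=\{x\in B_r\colon V(x)+|\phi(x)|^2\leq r^2\}.\]
These sets increase to $\R^d$, up to a null set, and $|\cG_r|/|B_r|\to1$. \emph{Rescaling by $r$} means replacing $a,s,F$ by their compositions with $x\mapsto rx$, replacing $Y$ by $r^{-1}Y(r\,\cdot)$, and replacing $V$ by $r^{-2}V(r\,\cdot)$. This preserves \eqref{V}, Proposition~\ref{prop_q}, and the definition of the $\cG_\rho$. Until the end of this subsection, we suppose that the environment has been rescaled so that
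\begin{equation}\label{avg}
\fint_{B_\rho}F\leq\Gamma\quad\text{for all }\rho\geq1.
\end{equation}

Fix $\gamma\in(1,2)$, and choose $\delta\in(0,1/2)$ so small that
\[\sigma=2-2\delta\qquad\text{satisfies}\qquad\kappa:=\frac{d+\gamma}\sigma-\frac d2<1.\]
Note that $\kappa\geq\gamma/\sigma$. Let $R\geq2$, and let $q_j$ be given by Proposition~\ref{prop_q} with $\rho=2^j$ and $k=2^{j(2-\delta)}$. Set
\[Q=\sum_{2\leq2^j\leq R}2^{j\sigma}q_j,\qquad H(y)=2R\big(\sqrt{R^2+|y|^2}-R\big).\]
The function $H$ is Lipschitz, with $0\leq\nabla^2H\leq2I$ and $c\min(|y|^2,R|y|)\leq H(y)\leq|y|^2$. Testing the equation for $Y_i$ with $\zeta\partial_iH(Y)$ gives
\[\cL H(Y)=-\partial_{ij}H(Y)\,a\nabla Y_i\cdot\nabla Y_j\geq-CF.\]
Also $\cL Q\geq-F\sum_j2^{-j\delta}$. So we can choose $C_0\geq1$ with $\cL(H(Y)+Q)\geq-C_0F$. The barrier is
\[W=1+H(Y)+Q+C_0(V\wedge R^2)\in H^1_\loc(\R^d).\]
By \eqref{V}, and because $q_j=1$ outside $B_{2^j}$,
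\begin{equation}\label{W1}
\cL W\geq-C_0\Gamma-C_0F\one_{\{V\geq R^2\}},\qquad W\geq c(1+|x|)^\sigma\ \text{ in }B_R.
\end{equation}
By \eqref{avg} and Proposition~\ref{prop_q} with $m\delta\geq d+6$, we have $\|q_j\|_{H^1(B_1)}\leq C2^{-3j}$. Therefore
\begin{equation}\label{W2}
\|Q\|_{H^1(B_1)}\leq C,\qquad\cL Q\leq0\ \text{ in }B_1,\qquad\|W\|_{L^2(\cG_1)}\leq C.
\end{equation}

\begin{prop}\label{prop_point}
Assume \eqref{steady} and \eqref{avg}. Let $w$ solve $\cL w=0$ in $B_R$, and suppose that
\begin{equation}\label{growth}
\rho^{-d}\int_{\cG_\rho}|w|\leq\rho^\gamma\ \text{ for }1\leq\rho\leq R,\qquad|w|\leq R^\gamma(1+|Y|/R)\ \text{ in }B_R.
\end{equation}
Then $|w|\leq CW$ in $B_R$, and $\int_{\cG_1}|w|+|\nabla w|\leq C$.
\end{prop}

\begin{proof}
For $1\leq k\leq R^2$, the inequality $W<k$ at a point of $B_R$ implies $|x|\leq Ck^{1/\sigma}$, $|Y|\leq C\sqrt k$, and $V<k$. So there is $C_1\geq1$ such that, with $K=(R/2C_1)^\sigma$,
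\begin{equation}\label{sublevel}
B_R\cap\{W<k\}\subseteq\cG_{C_1k^{1/\sigma}}\subseteq B_{R/2}\qquad\text{for }1\leq k\leq K.
\end{equation}
If $K<1$, then $R$ is bounded and $|w|\leq CW$ follows from \eqref{growth}. Suppose that $K\geq1$, and let
\[\Sigma(k)=\esssup_{B_R}\frac{|w|}{1+W/k}.\]
Since $|Y|/R\leq C(1+W/K)$, we have $\Sigma(K)\leq CR^\gamma\leq CK^\kappa$.

Fix $k\in[1,K]$, write $\Sigma=\Sigma(k)$, and let $z=\pm w-2\Sigma W/k$. Then $z\leq\Sigma(1-W/k)$. So, for $t\geq0$, the function $(z-t)_+$ is bounded, is compactly supported in $B_R$, and vanishes on $\{V\geq R^2\}$. Put $y(t)=\int(z-t)_+$. Testing with $(z-t)_+$ and using \eqref{W1} gives
\[\int|\nabla(z-t)_+|^2\leq C(\Sigma/k)\,y(t).\]
We now follow Stampacchia's argument. The Sobolev inequality in $W^{1,1}$ gives $y\leq C|\{z>t\}|^{1/d+1/2}\|\nabla(z-t)_+\|_{L^2}$, and $|\{z>t\}|=-y'(t)$. Hence $y\leq C(\Sigma/k)(-y')^{1+2/d}$. Integrating this inequality shows that
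\[\esssup z\leq C\Sigma^{\frac d{d+2}}\big(k^{-d/2}y(0)\big)^{\frac2{d+2}}.\]
By \eqref{sublevel} and \eqref{growth}, $k^{-d/2}y(0)\leq Ck^\kappa$. Young's inequality then gives $|w|\leq\vartheta\Sigma+C_\vartheta k^\kappa+2\Sigma W/k$ for every $\vartheta\in(0,1)$, and therefore
\[\Sigma(\vartheta k)\leq2\vartheta\,\Sigma(k)+C_\vartheta k^\kappa.\]
Choose $\vartheta$ with $2\vartheta^{1-\kappa}\leq1/2$. Iterating from $k=K$ shows that $\Sigma(k)\leq C$ for some $k\in[\vartheta,1)$. This proves that $|w|\leq CW$.

We can thus fix $C_2$ so that
\begin{equation}\label{z}
z^\pm=C_2W\pm w\qquad\text{satisfy}\qquad W\leq z^\pm\leq2C_2W\quad\text{and}\quad\cL z^\pm\geq-CF\ \text{ in }B_2.
\end{equation}
By \eqref{log} and \eqref{avg},
\begin{equation}\label{logz}
\int_{B_1}|\nabla\log z^\pm|^2\leq C.
\end{equation}
Since $|\nabla w|\leq C_2W(|\nabla\log z^+|+|\nabla\log z^-|)$, the last claim follows from \eqref{W2}.
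\end{proof}

\subsection{Regularity with two moments}

\begin{thm}\label{thm_reg}
Assume \eqref{steady}. On a set of full probability, for every $\alpha\in(0,1)$ there are a deterministic $C$ and a radius $R_0(\omega)<\infty$ such that, for $R_0\leq r\leq R/2$ and every solution of $\cL u=0$ in $B_R$,
\[\inf_{\ell\in\cH}r^{-d}\int_{\cG_r}|u-\ell|+r|\nabla u-\nabla\ell|\leq C(r/R)^{1+\alpha}\|u\|_R.\]
\end{thm}

\begin{proof}
Let $\gamma=1+\alpha$. We have $\rho^{-1}Y(\rho\,\cdot)\to x$ in $L^2_\loc$ and $|\cG_\rho|/|B_\rho|\to1$. So we may take $R_0$ so large that, for all $\rho\geq R_0$, we have $\fint_{B_\rho}F\leq\Gamma$, $|\cG_\rho|\geq|B_\rho|/2$, and
\begin{equation}\label{equiv}
C^{-1}(|c|+\rho|\xi|)\leq\rho^{-d}\int_{\cG_\rho}|c+\xi\cdot Y|\leq C(|c|+\rho|\xi|)\qquad\text{for all }c\in\R,\ \xi\in\R^d.
\end{equation}
We may assume that $0<\|u\|_R<\infty$. Define
\[\cE(\rho)=\inf_{\ell\in\cH}\rho^{-d}\int_{\cG_\rho}|u-\ell|,\qquad\cN(r)=\max\Big\{R^{-\gamma}\|u\|_R,\ \sup_{r\leq\rho\leq R}\rho^{-\gamma}\cE(\rho)\Big\}.\]

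\emph{Step 1: reduction to Proposition~\ref{prop_point}.} Let $R_0\leq r\leq R/2$, and let $\ell_\rho=c_\rho+\xi_\rho\cdot Y$ attain $\cE(\rho)$. We compare minimizers at radii within a factor of two using \eqref{equiv}, and sum over dyadic scales. Since $\gamma>1$, this gives
\[|c_\rho-c_r|+\rho|\xi_\rho-\xi_r|\leq C\cN(r)\rho^\gamma\qquad\text{for }r\leq\rho\leq R.\]
Moreover $|c_R|+R|\xi_R|\leq C\|u\|_R$, because $|u|\leq2\|u\|_R$ on $\cG_R$. Hence, for a suitable $C_3$, the function
\[w(x)=\frac{(u-\ell_r)(rx)}{C_3\cN(r)r^\gamma}\]
satisfies \eqref{growth} in the environment rescaled by $r$, with $R/r$ in place of $R$. By Proposition~\ref{prop_point}, the lefthand side in the theorem is at most $C\cN(r)r^\gamma$. It remains to show that $\cN(r)\leq CR^{-\gamma}\|u\|_R$.

\emph{Step 2: improvement over one scale.} We claim that there is a deterministic $\theta\in(0,1/2)$ such that, after increasing $R_0$,
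\begin{equation}\label{onestep}
\cE(\theta r)\leq(\theta r)^\gamma\cN(r)\qquad\text{for }R_0\leq r\leq R/2.
\end{equation}
Suppose that, for a given $\theta$, this fails along a sequence $(u_n,r_n,R_n)$ with $r_n\to\infty$. Let $w_n,W_n,Q_n,H_n,Y_n,z_n^\pm$ be the corresponding rescaled objects. We pass to subsequences freely.

By \eqref{logz}, \eqref{W2}, and the Poincar\'e inequality, $\log z_n^\pm$ is bounded in $H^1(B_1)$. So $z_n^\pm\to z^\pm$ and $w_n\to\overline w$ almost everywhere in $B_1$. The rescaled sets $\cG_1$ fill $B_1$ in measure. By \eqref{W2}, it follows that $z^\pm$ and $\overline w$ have $L^2(B_1)$-norm at most $C$, and that $w_n\one_{\cG_1}\to\overline w$ in $L^1(B_1)$.

For each $M$, the functions $z_n^\pm\wedge M$ are bounded in $H^1(B_1)$. By \eqref{kato} and \eqref{z}, they satisfy $\cL^\ve(z_n^\pm\wedge M)\geq-CF^\ve$ with $\ve=1/r_n$. Proposition~\ref{prop_lim} gives $\overline\cL(z^\pm\wedge M)\geq-C$. Letting $M\to\infty$, we obtain
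\[\overline\cL z^\pm\geq-C\quad\text{in }B_1.\]
By \eqref{W2} and the same proposition, $Q_n\rightharpoonup\overline Q$ in $H^1(B_1)$ with $\overline\cL\,\overline Q\leq0$. In measure, the rescaled $V$ tends to zero, and $H_n(Y_n)$ tends to a function $\overline H$ with $0\leq\nabla^2\overline H\leq2I$. Thus $W_n\to\overline W=1+\overline H+\overline Q$ in measure, and $\overline\cL\,\overline W\leq C$. Since $z^\pm=C_2\overline W\pm\overline w$, we conclude that
\[|\overline\cL\overline w|\leq C\quad\text{in }B_1.\]

Let $\gamma'=(\gamma+2)/2$. By interior regularity for constant coefficients, there are $c$ and $\xi$ with $|\overline w-c-\xi\cdot x|\leq C|x|^{\gamma'}$ in $B_{1/2}$. Using $c+\xi\cdot Y_n$ as a competitor for $w_n$ gives
\[\limsup_{n\to\infty}\frac{\cE(\theta r_n)}{r_n^\gamma\cN(r_n)}\leq C\theta^{\gamma'},\]
where $C$ is deterministic and independent of $\theta$. This is a contradiction if $C\theta^{\gamma'}<\theta^\gamma$.

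\emph{Step 3: iteration.} Let $\rho\in[R_0,R]$. If $\rho\geq\theta R/2$, then the choice $\ell=0$ gives $\rho^{-\gamma}\cE(\rho)\leq CR^{-\gamma}\|u\|_R$. Otherwise \eqref{onestep} gives $\rho^{-\gamma}\cE(\rho)\leq\cN(\rho/\theta)$. Downward induction over the scales $\theta^jR/2$ proves that $\cN(R_0)\leq CR^{-\gamma}\|u\|_R$.
\end{proof}

\subsection{The decay of the excess}

\begin{thm}\label{thm_exc}
Assume \eqref{steady}, and let $S\in L^p(\Omega;\R^{d\times d})$ for an admissible $p$. On a set of full probability, for every $\alpha\in(0,1)$ there are a deterministic $C$ and a radius $R_0(\omega)<\infty$ such that, for $R_0\leq r\leq R$ and every solution $u\in H^1(B_R)$ of $\cL u=0$,
\[\Exc(u;r)\leq C(r/R)^{2\alpha}\Exc(u;R).\]
\end{thm}

\begin{proof}
Let $\ve=\ve_n\to0$, and let $u_n$ solve $\cL^\ve u_n=0$ in $B_1$, with mean zero and $\fint_{B_1}|\nabla u_n|^2=1$. Along a subsequence, $u_n\rightharpoonup v$ in $H^1(B_1)$ and almost everywhere, and $\overline\cL v=0$ by \eqref{flux}. We first show that no energy concentrates where $u_n$ is large.

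Condition \eqref{adm} says exactly that $H^1(\partial B_1)$ embeds in $L^{2p/(p-2)}(\partial B_1)$, with $L^\infty$ understood if $p=2$. By Fubini's theorem there is a set $J\subseteq(1/2,3/4)$ with $|J|\geq1/8$ such that $\int_{\partial B_\rho}u_n^2+|\nabla u_n|^2\leq C$ for $\rho\in J$. Use \eqref{test} with
\[\zeta(x)=|J\cap(|x|,1)|/|J|,\qquad\beta(t)=[t-[t]_M]_N,\]
and let $N\to\infty$. H\"older's inequality and the Sobolev inequality on each sphere give
\[\int_{B_{1/2}}|\nabla u_n|^2\one_{\{|u_n|>M\}}\leq C\int_J\big\|(a^\ve+s^\ve)\one_{\{|u_n|>M\}}\big\|_{L^p(\partial B_\rho)}d\rho\leq C\big\|(a^\ve+s^\ve)\one_{\{|u_n|>M\}}\big\|_{L^p(B_1)}.\]
The righthand side vanishes as $M\to\infty$, uniformly in $n$, because $|a^\ve+s^\ve|^p$ is equi-integrable and $|\{|u_n|>M\}|\leq CM^{-2}$.

Now let $0\leq\zeta\in C^\infty_c(B_{1/2})$ and $M>\sup_{B_{1/2}}|v|$. By \eqref{test}, \eqref{flux}, and Egorov's theorem,
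\[\int\zeta\one_{\{|u_n|\leq M\}}a^\ve\nabla u_n\cdot\nabla u_n=-\int[u_n]_M(a^\ve+s^\ve)\nabla u_n\cdot\nabla\zeta\to-\int v\,\ab\nabla v\cdot\nabla\zeta=\int\zeta\,\ab\nabla v\cdot\nabla v.\]
The last two displays verify the hypothesis of \eqref{strong}. For $\theta\leq1/4$, interior regularity for $v$ and the ergodic theorem then give
\[\limsup_{n\to\infty}\fint_{B_\theta}|\nabla u_n-(e_i+\Phi_i^\ve)\partial_iv(0)|^2\leq C\theta^2,\]
where $C$ is deterministic. Choose $\theta$ with $C\theta^2<\theta^{2\alpha}$. Arguing by contradiction, we find $R_0$ such that $\Exc(u;\theta R)\leq\theta^{2\alpha}\fint_{B_R}|\nabla u|^2$ for all $R\geq R_0$ and all solutions in $B_R$. Applying this to $u-\ell$ gives $\Exc(u;\theta R)\leq\theta^{2\alpha}\Exc(u;R)$. Iterate, and use $\Exc(u;r)\leq(\rho/r)^d\Exc(u;\rho)$ for the last scale.
\end{proof}

\subsection{The counterexample}\label{sec_counter}
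We use the approximation theorem of Lax \cite{Lax} and Malgrange \cite{Mal} in the following form. If $b$ is smooth, then every solution of $-\Delta u+b\cdot\nabla u=0$ in an open ball is a limit, in $C^1$ on compact subsets, of solutions in $\R^d$.

\begin{thm}\label{thm_counter}
Suppose that $p\geq2$ is not admissible. There is an environment satisfying \eqref{steady}, with $A=I$, $S\in L^p$, and $b$ bounded together with all its derivatives, that has the following property. Almost surely, there are radii with $r_k\to\infty$ and $R_k/r_k\to\infty$, and solutions of $\cL u_k=0$ in $\R^d$, such that
\[\Exc(u_k;r_k)\geq c\Big(\frac{R_k}{r_k}\Big)^{d-1}\fint_{B_{R_k}}|\nabla u_k|^2>0.\]
\end{thm}

\begin{proof}
Let $n=d-1$, so that either $2\leq p<n$ or $p=n=2$. Write $x=(x_1,y)$, let $B'_\rho$ denote balls in $\R^n$, and let $O=B'_{1/2}$. For a field $h=(h_2,\ldots,h_d)$ on $\R^n$, set $s_{1j}=-s_{j1}=h_j(y)$, with all other entries zero. Then $\cL=-\Delta+(\nabla\cdot h)\partial_1$ describes a shear flow.

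\emph{Step 1: the profiles.} For $\eta\in(0,1/4)$ there is a nonzero $\varphi\in C^\infty_c(\R^n)$, supported in $\overline{B'_\eta}$, such that $\|\nabla\varphi\|_{L^p}\to0$ as $\eta\to0$ and, with constants independent of $\eta$,
\begin{equation}\label{bump}
\int\varphi|\nabla\varphi|^2\geq c_0\int|\nabla\varphi|^2,\qquad\int|\nabla\varphi|^2\psi^2\leq C\int|\nabla\psi|^2\ \text{ for }\psi\in H^1_0(O).
\end{equation}
If $p<n$, take $\varphi=\varphi_0(\cdot/\eta)$ for a fixed nonnegative bump $\varphi_0$. Then $|\nabla\varphi|\leq C/|y|$, and Hardy's inequality applies. If $p=n=2$, take $\varphi=\chi(\log|y|/\log\eta)$, where $\chi$ is smooth and increases from $0$ to $1$ on $[1,2]$. Then $\int|\nabla\varphi|^2=C/|\log\eta|$ and $|\nabla\varphi|\leq C/(|y|\,|\log|y||)$, and the logarithmic Hardy inequality applies.

\emph{Step 2: the environment.} Let $\omega_k$, $k\geq1$, be independent and uniform on $\R^n/\mathbb Z^n$. Set
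\[h=\sum_kh^k,\qquad h^k(y)=N_k\sum_{z\in\mathbb Z^n}(\nabla\varphi_k)(y/L_k-\omega_k-z),\]
where $\varphi_k$ is the profile with parameter $\eta_k$. Put $\theta_k=(k+20^n)^{-1/n}$ and $L_0=1$. We choose the other parameters inductively, in the following order.
\begin{itemize}
\item $N_k=C_*(1+M_k)$, where $M_k=\sum_{j<k}\|h^j\|_{L^\infty}$ and $C_*$ is a large constant.
\item $\eta_k\leq2^{-k}\theta_k$ is so small that $N_k\|\nabla\varphi_k\|_{L^p}\leq2^{-k}$.
\item $L_k\geq2^kL_{k-1}$ is so large that the derivatives of $h^k$ of orders $1,\ldots,k$ are bounded by $2^{-k}$, and $1/L_1,\ldots,1/L_k$ are rationally independent.
\end{itemize}
The group $\tau_x\omega=(\omega_k-y/L_k)_k$ is ergodic by the rational independence. Moreover $S\in L^p$, and $b$ is bounded with all its derivatives.

The probability that the support of $h^j$ meets $B'_{L_{j-1}}$ is at most $C2^{-jn}$, while $\sum_k\theta_k^n=\infty$. By the two Borel--Cantelli lemmas, almost surely the sum defining $h$ is locally finite, and there are infinitely many $k$ for which $|\omega_k|<\theta_k$ and all $h^j$ with $j>k$ vanish on $B'_{L_k}$.

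\emph{Step 3: a concentrated solution.} Fix such a $k$ and drop the index. Rescale by $L_k$ and translate $y$ by $\omega_k$, so that the old origin becomes $x_*=(0,-\omega_k)$. On $O$ we now have $h=N\nabla\varphi+h'$ with $|h'|\leq M$. The function $u=e^{\mu x_1}\psi(y)$ solves $\cL u=0$ in $\R\times O$ if $\psi$ is a Dirichlet eigenfunction of $-\Delta+\mu\nabla\cdot h-\mu^2$ with eigenvalue zero. The quadratic form of this operator is
\[\mathcal Q_\mu(\psi)=\int_O|\nabla\psi|^2-2\mu N\psi\nabla\varphi\cdot\nabla\psi-\big(\mu^2\psi^2+2\mu\psi h'\cdot\nabla\psi\big).\]
Let $\mu_*=1/(c_0N)$. If $C_*$ is large, then $\mu_*\leq1$ and, for $0\leq\mu\leq\mu_*$, the Poincar\'e inequality bounds the absolute value of the integral of the last bracket by $\frac12\int|\nabla\psi|^2$. By \eqref{bump}, $\mathcal Q_{\mu_*}(\varphi)<0$. The lowest eigenvalue is continuous in $\mu$ and positive at $\mu=0$, so it vanishes at some $\mu\in(0,\mu_*)$. Let $\psi$ be the eigenfunction, with $\|\nabla\psi\|_{L^2(O)}=1$. Then $\mathcal Q_\mu(\psi)=0$ and \eqref{bump} give
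\[\tfrac12\leq2\mu N\|\psi\nabla\varphi\|_{L^2}\|\nabla\psi\|_{L^2(B'_\eta)}\leq C\|\nabla\psi\|_{L^2(B'_\eta)}.\]

Let $r=3\theta$, $R=1/4$, and $T=(-\theta,\theta)\times B'_\eta\subseteq B_r(x_*)$. We have shown that
\[\int_T|\nabla u|^2\geq c\theta,\qquad\int_{B_r(x_*)}|\nabla u|^2\leq C\theta,\qquad\int_{B_R(x_*)}|\nabla u|^2\leq C.\]
By the approximation theorem, a solution on $\R^d$ satisfies the same bounds with slightly different constants. We denote it again by $u$.

Let $\ell\in\cH$ attain the excess of $u$ on $B_r(x_*)$. Then $\|\nabla\ell\|^2_{L^2(B_r(x_*))}\leq C\theta$. As $k\to\infty$, the original radius $3\theta_kL_k$ diverges and $|T|/|B_r|\to0$. By the ergodic theorem, the slope $\xi$ of $\ell$ satisfies $|\xi|^2|B_r|\leq C\theta$, and equi-integrability of $|e_i+\Phi_i|^2$ gives $\int_T|\nabla\ell|^2=o(\theta)$. So the excess is at least $c\theta^{1-d}$ for large $k$. Undoing the rescaling completes the proof.
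\end{proof}

\section{The Liouville theorem}\label{sec_lvl}

In this section we let $R\to\infty$ in the estimates of Section~\ref{sec_lsr}. The first part of the theorem requires only two moments. The second extends the Liouville theorem of \cite{F1}, with its own growth condition, to every admissible exponent.

\begin{thm}\label{thm_lvl}
Assume \eqref{steady}. The following hold almost surely, for every $\alpha\in(0,1)$ and every solution of $\cL u=0$ in $\R^d$.
\begin{enumerate}
\item The function $u$ belongs to $\cH$ if and only if $\liminf_{R\to\infty}R^{-1-\alpha}\|u\|_R=0$.
\item Suppose that $S\in L^p$ for an admissible $p$, and let $2_*=2p/(p-2)$, with the supremum norm understood if $p=2$. Then $u\in\cH$ provided that
\[\liminf_{R\to\infty}R^{-2\alpha}\fint_{B_R}|\nabla u|^2=0\qquad\text{or}\qquad\liminf_{R\to\infty}R^{-1-\alpha}\Big(\fint_{B_R}|u|^{2_*}\Big)^{1/2_*}=0.\]
\end{enumerate}
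\end{thm}

\begin{proof}
Every $\ell\in\cH$ satisfies $\|\ell\|_R=O(R)$. Conversely, under the growth condition of (1), Theorem~\ref{thm_reg} and \eqref{equiv} show that for each $r\geq R_0$ there is a unique $\ell_r\in\cH$ with $u=\ell_r$ on $\cG_r$. The sets $\cG_r$ increase to $\R^d$, so $\ell_r$ is independent of $r$ and equals $u$.

For (2), the first condition and Theorem~\ref{thm_exc} give $\Exc(u;r)=0$ for all $r\geq R_0$, and we conclude in the same way. Under the second condition, test with $\zeta^2[u]_M$ for a cutoff $\zeta$ on $B_R$ and let $M\to\infty$. H\"older's inequality gives
\[\fint_{B_{R/2}}|\nabla u|^2\leq\frac C{R^2}\Big(\fint_{B_R}|a+s|^p\Big)^{2/p}\Big(\fint_{B_R}|u|^{2_*}\Big)^{2/2_*}.\]
By the ergodic theorem, the second condition therefore implies the first.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.
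\bibitem{AD} D. Albritton and H. Dong, Regularity properties of passive scalars with rough divergence-free drifts, arXiv:2107.12511.
\bibitem{AK} S. Armstrong and T. Kuusi, Renormalization group and elliptic homogenization in high contrast, arXiv:2405.10732.
\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{AM} M. Avellaneda and A. Majda, An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows, \emph{Comm. Math. Phys.} 138 (1991).
\bibitem{BM} M. Ba and P. Mathieu, A Sobolev inequality and the individual invariance principle for diffusions in a periodic potential, \emph{SIAM J. Math. Anal.} 47 (2015).
\bibitem{BFO} P. Bella, B. Fehrman, and F. Otto, A Liouville theorem for elliptic systems with degenerate ergodic coefficients, \emph{Ann. Appl. Probab.} 28 (2018).
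\bibitem{BS} P. Bella and M. Sch\"affner, Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations, \emph{Comm. Pure Appl. Math.} 74 (2021).
\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma, and A. Yadin, Disorder, entropy and harmonic functions, \emph{Ann. Probab.} 43 (2015).
\bibitem{BCKW} M. Biskup, X. Chen, T. Kumagai, and J. Wang, Quenched invariance principle for a class of random conductance models with long-range jumps, \emph{Probab. Theory Related Fields} 180 (2021).
\bibitem{Fa} A. Fannjiang, Boundary value problem with unbounded, fast oscillatory random flows, \emph{J. Differential Equations} 143 (1998).
\bibitem{FK} A. Fannjiang and T. Komorowski, A martingale approach to homogenization of unbounded random flows, \emph{Ann. Probab.} 25 (1997).
\bibitem{F1} B. Fehrman, Large-scale regularity in stochastic homogenization with divergence-free drift, arXiv:2006.16892, version of June 2020.
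\bibitem{F2} B. Fehrman, Large-scale regularity in stochastic homogenization with divergence-free drift, \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{GNO} A. Gloria, S. Neukamm, and F. Otto, A regularity theory for random elliptic operators, \emph{Milan J. Math.} 88 (2020).
\bibitem{JKO} V. Jikov, S. Kozlov, and O. Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.
\bibitem{KO} T. Komorowski and S. Olla, On the superdiffusive behavior of passive tracer with a Gaussian drift, \emph{J. Stat. Phys.} 108 (2002).
\bibitem{KT} G. Kozma and B. T\'oth, Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices, \emph{Ann. Probab.} 45 (2017).
\bibitem{Lau} A. Lau, Stochastic homogenization of coarse-grained elliptic equations, arXiv:2512.18469.
\bibitem{Lax} P. Lax, A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations, \emph{Comm. Pure Appl. Math.} 9 (1956).
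\bibitem{Mal} B. Malgrange, Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution, \emph{Ann. Inst. Fourier} 6 (1956).
\bibitem{Na} J. Nash, Continuity of solutions of parabolic and elliptic equations, \emph{Amer. J. Math.} 80 (1958).
\bibitem{Oel} K. Oelschl\"ager, Homogenization of a diffusion process in a divergence-free random field, \emph{Ann. Probab.} 16 (1988).
\bibitem{T1} B. T\'oth, Quenched central limit theorem for random walks in doubly stochastic random environment, \emph{Ann. Probab.} 46 (2018).
\bibitem{T2} B. T\'oth, Central limit theorem for random walk in degenerate divergence-free random environment: $\mathcal H_{-1}$ reloaded with relaxed ellipticity, arXiv:2602.16479.
\bibitem{Zh} V. Zhikov, Remarks on the uniqueness of a solution of the Dirichlet problem for second-order elliptic equations with lower-order terms, \emph{Funct. Anal. Appl.} 38 (2004).
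\end{thebibliography}

\end{document}
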